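\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\title{Desingularization of Arbitrary Point Vortex Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every equilibrium of finitely many point vortices, in a bounded
planar domain or in a uniformly moving frame in the plane, is a limit of smooth
steady Euler flows. No nondegeneracy or stability is assumed. The flows are
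obtained by maximizing a renormalized energy, after each vortex has been
surrounded by a ring of very weak vortex pairs. We also prove that the
corresponding statement for cores of one sign is false. In particular, steady
vortex patches cannot concentrate at a fold of the Robin function.
\end{abstract}

\maketitle

\section{Introduction}

An ideal fluid of unit density in a planar domain $D$ obeys the Euler equations
\begin{equation}\label{euler}
\partial_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v=-\nabla P,\qquad
\nabla\cdot\mathbf v=0,
\end{equation}
with $\mathbf v$ tangent to $\partial D$. Its vorticity
$\omega=\partial_1\mathbf v_2-\partial_2\mathbf v_1$ is carried by the flow:
\begin{equation}\label{vort}
\partial_t\omega+\mathbf v\cdot\nabla\omega=0.
\end{equation}
If $\omega$ is concentrated near points $z_1,\dots,z_k$, with circulations
$\kappa_1,\dots,\kappa_k$, one replaces \eqref{vort} by the point vortex system
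\begin{equation}\label{pv}
\kappa_j\dot z_j=-\nabla^\perp_{z_j}W,\qquad j=1,\dots,k,
\end{equation}
where $W$ is the Kirchhoff--Routh function; see \cite{MP}.

The desingularization problem asks which equilibria of \eqref{pv} are limits of
steady solutions of \eqref{vort}. Steady vortices can concentrate only at a
critical point of $W$; see \cite{CGPY} for the case of patches. The converse has
been studied since the work of Turkington \cite{T}, under additional hypotheses
on the critical point. Variational methods reach global maxima and strict local
maxima of $W$ \cite{T,EM,SV,CWZ}, and Cao and Wang \cite{CW} extended the latter
case to the vortex-wave system. Reduction methods reach critical points that are
nondegenerate, or stable in a topological sense \cite{CLW,CPY,LWZ}. For
stationary, translating and rotating configurations in the plane, the general
theorem of Hassainia and Wheeler \cite{HW} requires nondegeneracy modulo the
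symmetries. See \cite{Wan} for earlier work, and \cite{BCGHM} for a recent
construction and further references.

Finite cores perturb $W$, and each of these hypotheses ensures that the
equilibrium survives the perturbation. This holds in a generic bounded domain
\cite{BMP}, but it can fail in a given one. A point where a maximum and a saddle
have merged, for example, can be removed by an arbitrarily small change of $W$.
In the plane there are equilibria that belong to continuous families not
generated by symmetries, such as those given by the Adler--Moser polynomials
\cite{Cl}. To our knowledge it has remained open whether being an equilibrium is
enough.

We answer this question. Every equilibrium is a limit of smooth steady flows
that have exactly the given circulations and in which the vorticity of the wrong
sign has arbitrarily small mass (Theorem \ref{main}). If vorticity of the wrong
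sign is forbidden altogether, the answer is negative (Theorems \ref{fold} and
\ref{plane}).

Our tool is the vorticity method of Arnold, Turkington and Burton
\cite{AK,T,Bu}, in the form given to it in \cite{CW}. There the vorticity is
confined to small discs, and the infinite self-energy of the point vortices is
discarded, so that points and cores are governed by one finite functional. We
maximize such a functional, but we also prescribe the centre of each core. The
Lagrange multipliers of these constraints are the forces on the cores, and it
remains to make them vanish. At a degenerate equilibrium this cannot in general
be done by moving the cores. We therefore surround each vortex by a ring of weak
vortex pairs, which hold their position by swimming against the current. The
multipole moments of such a ring can be adjusted at will, and they produce
arbitrary small forces and torques, except for those excluded by a symmetry of
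the problem.

That symmetries are the only obstruction is a familiar pattern in gluing
problems, as in Corvino's work on scalar curvature \cite{Co}. The negative
results combine a virial identity with isoperimetric inequalities. This device
goes back to Lions \cite{Li}, and it was applied to vortices in \cite{GSPY} and,
in quantitative form, in \cite{Pa}.

Section 2 contains the notation and the statements. The variational problem for
the cores is solved in Section 3, and the rings are studied in Section 4.
Theorem \ref{main} is proved in Section 5, and the two negative results in
Section 6.

\section{Main results}

\subsection{Notations}

We identify $\R^2$ with $\C$, so that $x\cdot y=\re(x\bar y)$ and $x^\perp=ix$.
The disc of radius $r$ about $x$ is $B_r(x)$, the area of a set $A$ is $|A|$, and
$I_A$ is its characteristic function. We put $N(x)=-\frac1{2\pi}\ln|x|$. A
\emph{rigid field} is a vector field $X(x)=v+i\vartheta x$ with $v\in\C$ and
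$\vartheta\in\R$. For such a field $X\cdot\nabla$ commutes with $\Delta$, and
\begin{equation}\label{rigid}
\big(X(x)-X(y)\big)\cdot\nabla N(x-y)=0.
\end{equation}
In particular $\int\omega\,X\cdot\nabla(N*\omega)\,dx=0$ for every bounded
$\omega$ with compact support.

We treat two settings together.
\begin{itemize}
\item[(a)] $D$ is a bounded domain with smooth boundary, and
$G(x,y)=N(x-y)-h(x,y)$ is its Dirichlet Green's function. The background stream
function $\psi_0$ is harmonic in $D$ and constant on each component of
$\partial D$.
\item[(b)] $D=\R^2$, $h=0$ and $G(x,y)=N(x-y)$. The function $\psi_0$ is zero,
linear, or a multiple of $|x|^2$.
\end{itemize}
The Robin function is $H(x)=\frac12h(x,x)$. The stream function of a vorticity
$\omega$ is
\[
\Psi=\psi_0+G\omega,\qquad G\omega(x)=\int_DG(x,y)\omega(y)\,dy .
\]

\subsection{Steady flows and equilibria}

\begin{definition}
A function $\omega\in C_c^\infty(D)$ is \emph{steady} if
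$\nabla^\perp\Psi\cdot\nabla\omega=0$.
\end{definition}

In case (a) this gives a steady solution of \eqref{euler} with velocity
$-\nabla^\perp\Psi$. In case (b) it gives a stationary, a uniformly translating
or a uniformly rotating solution, according to the choice of $\psi_0$.

A \emph{configuration} is a finite family $c=(x_a,\gamma_a)_a$ of distinct points
$x_a\in D$ and nonzero real numbers $\gamma_a$. Its Kirchhoff--Routh function and
the \emph{force} on its $a$-th vortex are
\begin{equation}\label{W}
W(c)=\sum_a\gamma_a\psi_0(x_a)+\frac12\sum_{a\ne b}\gamma_a\gamma_bG(x_a,x_b)
-\sum_a\gamma_a^2H(x_a),\qquad F_a(c)=\nabla_{x_a}W(c).
\end{equation}
For $\psi_0=0$, the function $\mathcal K_k$ of \cite{CW} is $-2W$. A
configuration is an \emph{equilibrium} if all its forces vanish. Thus
$(z_i,\kappa_i)_{i=1}^k$ is an equilibrium exactly when $\nabla\psi_i(z_i)=0$ for
all $i$, where
\begin{equation}\label{psii}
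\psi_i=\psi_0+\sum_{j\ne i}\kappa_jG(\cdot,z_j)-\kappa_ih(\cdot,z_i).
\end{equation}

\subsection{Main results}

\begin{theorem}\label{main}
In either setting, let $(z_i,\kappa_i)_{i=1}^k$ be a configuration. The following
are equivalent.
\begin{itemize}
\item[(A)] The configuration is an equilibrium.
\item[(B)] For every small $r>0$ there is a steady $\omega^r\in C_c^\infty(D)$
such that
\[
\supp\omega^r\subset\bigcup_{i=1}^kB_r(z_i),\qquad
\int_{B_r(z_i)}\omega^r\,dx=\kappa_i,\qquad
\int_{B_r(z_i)}|\omega^r|\,dx\le|\kappa_i|+r\quad(1\le i\le k).
\]
\end{itemize}
When they hold, $\omega^r$ can be taken to consist of $k(2n+1)$ disjoint cores,
with $n$ independent of $r$. In each core it has one sign and is a nondecreasing
function of $\Psi$.
\end{theorem}

\begin{remark}
As $r\to0$ we have $\omega^r\rightharpoonup\sum\kappa_i\delta_{z_i}$ and
$|\omega^r|\rightharpoonup\sum|\kappa_i|\delta_{z_i}$ as measures. The velocity
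converges to that of the point vortices, locally uniformly away from the $z_i$.
\end{remark}

The next result concerns a single vortex, whose equilibria are the critical
points of $H$ when $\psi_0=0$. A critical point $z$ of $H$ is a \emph{fold} if
$D^2H(z)e=0$ and $\partial_e^3H(z)\neq0$ for some unit vector $e$. A
\emph{steady patch} is a nonempty open set $A\Subset D$ such that $GI_A$ is
constant on $\partial A$. This notion does not depend on the circulation.

\begin{theorem}\label{fold}
Let $D$ be a bounded simply connected domain with smooth boundary, and let $z$ be
a fold of $H$. For every $\Lambda>0$ there is $r>0$ such that $B_r(z)$ contains
no steady patch $A$ with $\diam A\le\Lambda|A|^{1/2}$.
\end{theorem}

\begin{remark}
The patches constructed in \cite{T,CPY,CW} satisfy a diameter bound of this
kind. Folds do occur. Let $0<\beta<\frac14$, $\phi(0)=0$ and
$\phi'(w)=1+w^2+\beta w^3+\frac12w^4$. For $w=e^{it}$ we have
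$\re\phi'\ge(\cos2t+\frac12)^2+\frac14-\beta>0$. Hence $\phi$ maps the unit disc
conformally onto a smooth domain, in which
\[
4\pi H(\phi(w))=-\ln|\phi'(w)|-\ln(1-|w|^2)
=2(\operatorname{Im}w)^2-\beta\re w^3+O(|w|^4).
\]
Since $\phi(w)=w+O(w^3)$, the origin is a fold.
\end{remark}

Finally, the last inequality in (B) cannot be improved to
$\int_{B_r(z_i)}|\omega^r|=|\kappa_i|$.

\begin{theorem}\label{plane}
Let $D=\R^2$, $\psi_0=0$ and $k\ge2$. Let $(z_i,\kappa_i)_{i=1}^k$ be an
equilibrium, and let $B_1,\dots,B_k$ be open discs with disjoint closures. There
is no steady $\omega\in C_c^\infty(\bigcup B_i)$ such that
$\int_{B_i}\omega=\kappa_i$ and $\kappa_i\omega\ge0$ in $B_i$ for all $i$.
\end{theorem}

This does not conflict with \cite{HW}, where the circulations may vary with the
size of the cores.

\section{Variational problem}

In this section $\mathcal C$ is a compact set of configurations with a fixed
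number $p$ of vortices. All estimates are uniform for $c\in\mathcal C$. Let
$B=B_3(0)$, let $\|\cdot\|$ be the norm of $L^2(B)$, and put
\[
\mathcal A=\Big\{w\in L^2(B):\ w\ge0,\ \int w=1,\ \int y\,w(y)\,dy=0\Big\},\qquad
E(w)=\frac12\iint N(y-y')w(y)w(y')\,dy\,dy'.
\]
Let $e_0>0$ be a small absolute constant, to be fixed in Lemma \ref{profile}.
Choose $f\in C^\infty(\R)$ with
\[
f=0\ \text{ on }(-\infty,0],\qquad
0<f'(s)\le1\ \text{ and }\ s-e_0\le f(s)\le s\quad\text{for }s>0,
\]
and set $S(w)=\int_B\int_0^{w(y)}f^{-1}(t)\,dt\,dy$. Then
$S(w)-\frac12\|w\|^2$ is convex on $\mathcal A$, with values in $[0,e_0]$.

Given a small $\tau>0$, a configuration $c\in\mathcal C$ and
$w=(w_a)\in\mathcal A^p$, define
\[
\omega_a(x)=\frac{\gamma_a}{\tau^2}\,w_a\Big(\frac{x-x_a}\tau\Big),\qquad
\omega=\sum_a\omega_a .
\]
The energy of $\omega$ is
\[
\int\psi_0\omega+\frac12\int\omega\,G\omega
=\frac1{4\pi}\ln\frac1\tau\sum_a\gamma_a^2+\sum_a\gamma_a^2E(w_a)+\mathcal I(w),
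\]
where
\[
\mathcal I(w)=\int\psi_0\omega+\frac12\sum_{a\ne b}\int\omega_a\,G\omega_b
-\frac12\sum_a\iint h(x,y)\omega_a(x)\omega_a(y)\,dx\,dy .
\]
Following \cite{CW}, we discard the divergent term. We maximize
\begin{equation}\label{energy}
\mathcal E(w)=\sum_a\gamma_a^2\big(E(w_a)-S(w_a)\big)+\mathcal I(w)
\qquad\text{over }\mathcal A^p .
\end{equation}
The kernels in $\mathcal I$ are smooth and vary by $O(\tau)$ over the cores.
Hence $\mathcal I=W(c)+O(\tau)$ on $\mathcal A^p$, and the quadratic part of
$\mathcal I$ is $O(\tau)\sum\|g_a\|^2$ on functions $g_a$ with $\int g_a=0$.

Below, $J_l$ is the Bessel function of order $l$ and $j_l$ is its first positive
zero. We use $2.4<j_0<2.5$ and $3.8<j_1<j_2<\cdots$.

\begin{lemma}\label{gap}
If $g\in L^2(B)$, $\int g=0$ and $\int y\,g=0$, then $E(g)\le\frac13\|g\|^2$.
\end{lemma}

\begin{proof}
On this subspace the form $2E$ is compact and invariant under rotations. Let
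$b^{-2}$ be its largest eigenvalue. We may take an eigenfunction of the form
$g(r)\cos l\theta$. It satisfies $N*g=b^{-2}g+\ell$ in $B$ with $\ell$ affine, so
$-\Delta g=b^2g$, and it is a multiple of $J_l(br)\cos l\theta$.

For $l=0$ the constraint $\int g=0$ gives $J_1(3b)=0$. For $l=1$ the constraint
$\int yg=0$ gives $J_2(3b)=0$. For $l\ge2$ we have $\ell=0$, and $N*g$ is a
multiple of $r^{-l}\cos l\theta$ outside $B$. Matching derivatives at $r=3$ gives
$3bJ_l'(3b)+lJ_l(3b)=0$, that is, $J_{l-1}(3b)=0$. In all cases $3b>3.8$, so
$b^{-2}<\frac23$.
\end{proof}

Let $w_*\in\mathcal A$ be the multiple of $J_0(|y|)I_{\{|y|<j_0\}}$ with integral
one, and let $U_*=N*w_*$. The function $U_*-w_*$ is radial and harmonic for
$|y|<j_0$, so it equals a constant $\mu_*$ there. Since $U_*$ decreases strictly
with $|y|$, we have $w_*=(U_*-\mu_*)_+$.

\begin{lemma}\label{exist}
For small $\tau$ the functional $\mathcal E$ has a unique maximizer $w$. It
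depends continuously on $c$, and $\|w_a-w_*\|^2\le6e_0+C\tau$ for all $a$.
\end{lemma}

\begin{proof}
Differences of elements of $\mathcal A$ satisfy the constraints of Lemma
\ref{gap}. By that lemma, the convexity of $S-\frac12\|\cdot\|^2$ and the bound on
the quadratic part of $\mathcal I$, the functional $\mathcal E$ is strongly
concave for small $\tau$, uniformly in $c$. It is also continuous on the closed
convex set $\mathcal A^p$. So it has a unique maximizer.

For $v\in\mathcal A$ and $g=v-w_*$ we have
\[
\Big(E(v)-\tfrac12\|v\|^2\Big)-\Big(E(w_*)-\tfrac12\|w_*\|^2\Big)
=\int(U_*-\mu_*-w_*)g+E(g)-\tfrac12\|g\|^2\le-\tfrac16\|g\|^2 .
\]
Indeed, $U_*-\mu_*-w_*$ vanishes for $|y|\le j_0$ and is negative elsewhere,
where $g\ge0$. Comparing the maximizer with the element obtained by replacing
$w_a$ by $w_*$, we obtain the estimate. Finally, $\mathcal E$ depends
continuously on $c$, uniformly on bounded subsets of $\mathcal A^p$. By strong
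concavity, so does its maximizer.
\end{proof}

From now on $\omega$ is the vorticity of the maximizer and $\Psi$ is its stream
function.

\begin{lemma}\label{profile}
If $e_0$ is small enough, then for small $\tau$ there are affine functions
$\ell_a$ such that
\begin{equation}\label{EL}
\omega_a=\gamma_a\tau^{-2}f\big(\Psi/\gamma_a-\ell_a\big)\quad\text{in }B_{3\tau}(x_a),
\qquad \supp\omega_a\subset\overline{B_{5\tau/2}(x_a)} .
\end{equation}
In particular $\omega\in C_c^\infty(D)$.
\end{lemma}

\begin{proof}
Up to an additive constant, the derivative of $\mathcal E$ with respect to $w_a$
is $\gamma_a^2(U_a-f^{-1}(w_a))$, where
\[
U_a(y)=\Psi(x_a+\tau y)/\gamma_a-\text{const}=N*w_a(y)+O(\tau).
\]
The map $v\mapsto(\int v,\int yv)$ sends the cone of nonnegative functions onto a
set that has $(1,0)$ in its interior. The Kuhn--Tucker theorem therefore gives an
affine $\ell$ with $U_a-f^{-1}(w_a)\le\ell$ in $B$, with equality where $w_a>0$.
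Thus $w_a=f(U_a-\ell)$.

Let $o(1)$ denote quantities that are small when $e_0$, and then $\tau$, are
small. By Lemma \ref{exist}, $U_a=U_*+o(1)$ uniformly in $B$. Since $w_*$ has a
positive lower bound on $B_2(0)$, the set $\Sigma=\{w_a>0\}\cap B_2(0)$ fills at
least half of $B_2(0)$. On $\Sigma$,
\[
\ell-\mu_*=(U_a-U_*)-\big(f^{-1}(w_a)-w_*\big),
\]
which is $o(1)$ in $L^2(\Sigma)$. An affine function that is small in $L^2$ on
half of a disc is uniformly small on $B$. Hence
$U_a-\ell=U_*-\mu_*+o(1)$ in $B$, and this is negative for
$\frac52\le|y|\le3$. This proves \eqref{EL}. Smoothness follows from \eqref{EL} by
elliptic regularity, because $f$ is smooth.
\end{proof}

The force on the $a$-th core is
\[
F_a^\tau(c)=\int\omega_a\nabla\Psi\,dx=\int\omega_a\nabla(\Psi-N*\omega_a)\,dx .
\]

\begin{lemma}\label{force}
For small $\tau$ the following hold.
\begin{itemize}
\item[(i)] $F_a^\tau$ is continuous on $\mathcal C$, and $F_a^\tau=F_a+O(\tau)$.
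\item[(ii)] For every rigid field $X$,
$\int\omega_a\,X\cdot\nabla\Psi\,dx=X(x_a)\cdot F_a^\tau(c)$.
\item[(iii)] If $F_a^\tau(c)=0$ for all $a$, then $\omega$ is steady, and in each
core it is a nondecreasing function of $\Psi$.
\end{itemize}
\end{lemma}

\begin{proof}
The second expression for $F_a^\tau$ involves only smooth kernels, so (i) follows
from Lemma \ref{exist}. By \eqref{EL}, $\omega_a\nabla(\Psi-\gamma_a\ell_a)$ is the
gradient of a function with compact support. A rigid field is affine and
divergence free, and $x_a$ is the centre of $\omega_a$. Therefore
\[
\int\omega_a\,X\cdot\nabla\Psi=\gamma_a\nabla\ell_a\cdot\int\omega_aX
=\gamma_a^2\,\nabla\ell_a\cdot X(x_a).
\]
Constant fields give $F_a^\tau=\gamma_a^2\nabla\ell_a$, and (ii) follows. If the
forces vanish, the $\ell_a$ are constant, and \eqref{EL} gives (iii).
\end{proof}

\section{Clusters of vortices}

\subsection{Forces and torques produced by multipoles}

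Fix an equilibrium $(z_i,\kappa_i)_{i=1}^k$. Suppose that each $z_i$ is replaced
by a \emph{cluster} of point vortices $\omega_i=\sum_{a\in\mathcal N_i}\gamma_a\delta_{x_a}$
with
\begin{equation}\label{cluster}
\supp\omega_i\subset B_{2\eps}(z_i),\qquad
\sum_{a\in\mathcal N_i}\gamma_a=\kappa_i,\qquad
\sum_{a\in\mathcal N_i}|\gamma_a|\le2|\kappa_i| .
\end{equation}
Its \emph{moments} are
$Q_{i,m}=\sum_{a\in\mathcal N_i}\gamma_a(x_a-z_i)^m\in\C$ for $m\ge1$.

Let $\mathfrak X$ be the $3k$-dimensional space of $k$-tuples
$\mathbf X=(X_1,\dots,X_k)$ of rigid fields. The total forces and torques on the
clusters form an element $\mathcal F$ of the dual space $\mathfrak X^*$:
\[
\mathcal F[\mathbf X]=\sum_i\sum_{a\in\mathcal N_i}X_i(x_a)\cdot F_a .
\]
Put $G_{ij}=G$ for $i\ne j$, and $G_{ii}=-h$. By \eqref{rigid}, the singular
interactions within a cluster cancel, and so
\begin{equation}\label{Fquad}
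\mathcal F[\mathbf X]=\sum_i\int X_i\cdot\nabla\psi_0\,d\omega_i
+\sum_{i,j}\iint X_i(x)\cdot\nabla_xG_{ij}(x,y)\,d\omega_i(x)\,d\omega_j(y).
\end{equation}
With $\psi_i$ as in \eqref{psii}, define near $z_i$
\[
\phi_i^{\mathbf X}=X_i\cdot\nabla\psi_i
+\sum_j\kappa_jX_j(z_j)\cdot\nabla_yG_{ij}(\cdot,z_j).
\]
This function is harmonic, because $\Delta\psi_0$ is constant. Write it as
$\re\sum_{m\ge0}\phi_{i,m}^{\mathbf X}(x-z_i)^m$. For an integer $M\ge2$ define a
real-linear map $L:\C^{kM}\to\mathfrak X^*$ by
\[
(LQ)[\mathbf X]=\sum_{i=1}^k\sum_{m=1}^M\re\big(\phi_{i,m}^{\mathbf X}Q_{i,m}\big).
\]

\begin{lemma}\label{expand}
Let $\eps$ be small. If \eqref{cluster} holds and $Q=(Q_{i,m})_{m\le M}$ satisfies
$|Q|\le\eps^{M+1/2}$, then $|\mathcal F-LQ|\le C\eps^{M+1}$. The constant depends
only on $M$ and on the equilibrium.
\end{lemma}

\begin{proof}
Insert $\omega_i=\kappa_i\delta_{z_i}+\sigma_i$ in \eqref{Fquad}. The terms without
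$\sigma$ sum to $\sum\kappa_iX_i(z_i)\cdot\nabla\psi_i(z_i)=0$. By the symmetry of
$G$ and $h$, the linear terms sum to $\sum_i\int\phi_i^{\mathbf X}d\sigma_i$. If
$u=\re\sum u_m(x-z_i)^m$ is harmonic in a fixed disc about $z_i$, then
\[
\int u\,d\sigma_i=\sum_{m=1}^M\re(u_mQ_{i,m})+O\big(\eps^{M+1}\sup|u|\big).
\]
So the linear terms equal $(LQ)[\mathbf X]+O(\eps^{M+1})$. The kernels of the
quadratic terms are harmonic in each variable. Applying the same formula twice,
we find that those terms are $O(\eps^{2M+1})$.
\end{proof}

Let $\mathfrak X_0$ be the space of those $\mathbf X$ for which each
$\phi_i^{\mathbf X}$ is constant near $z_i$. The spaces
$\{\mathbf X:\phi_{i,m}^{\mathbf X}=0\text{ for all }i\text{ and }1\le m\le M\}$
decrease to $\mathfrak X_0$ as $M$ grows, and they have finite dimension. We fix
$M$ so large that equality holds. Then
\begin{equation}\label{range}
\operatorname{range}L=\{\mathcal G\in\mathfrak X^*:\ \mathcal G=0\text{ on }\mathfrak X_0\}.
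\end{equation}
The next lemma shows that $\mathfrak X_0$ consists of symmetries.

\begin{lemma}\label{killing}
If $\mathbf X\in\mathfrak X_0$, then all $X_i$ are equal to one rigid field $X$.
Moreover, $\int\omega\,X\cdot\nabla(\psi_0+G\omega)\,dx=0$ for every
$\omega\in C_c^\infty(D)$ with $\int\omega=\sum\kappa_i$.
\end{lemma}

\begin{proof}
Put
\[
\Psi^0=\psi_0+\sum_j\kappa_jG(\cdot,z_j),\qquad
\dot\Psi=\sum_j\kappa_jX_j(z_j)\cdot\nabla_yG(\cdot,z_j).
\]
By \eqref{rigid}, $X_i\cdot\nabla\Psi^0+\dot\Psi=\phi_i^{\mathbf X}$ near $z_i$. The
left side is harmonic in the connected set $D\setminus\{z_1,\dots,z_k\}$, so it is
constant there. Near $z_j$ it differs by a smooth function from
\[
\kappa_j\big(X_i(z_j)-X_j(z_j)\big)\cdot\nabla N(x-z_j).
\]
Hence $X_i(z_j)=X_j(z_j)$ for all $i,j$. Two rigid fields that agree at two points
are equal, so all $X_i$ equal one field $X$, and
\begin{equation}\label{const}
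X\cdot\nabla\Psi^0+\dot\Psi\equiv C_0 .
\end{equation}
We now consider the two settings in turn.

Case 1: $D=\R^2$. By \eqref{rigid}, \eqref{const} says that
$X\cdot\nabla\psi_0\equiv C_0$. The integral in the lemma is then
$C_0\sum\kappa_i$. By \eqref{rigid} again, this number equals
$\sum\kappa_iX(z_i)\cdot\nabla\psi_i(z_i)=0$.

Case 2: $D$ is bounded. On $\partial D$ the function $\dot\Psi$ vanishes and
$\Psi^0$ is locally constant. So $(X\cdot\nu)\,\partial_\nu\Psi^0=C_0$, where $\nu$
is the outer normal. The flux of $X$ through the outer boundary curve is zero.
Thus $X\cdot\nu$ vanishes somewhere, and $C_0=0$. Since $\Psi^0$ is not constant,
uniqueness in the Cauchy problem shows that $\partial_\nu\Psi^0$ cannot vanish on
an arc. Hence $X\cdot\nu=0$ on $\partial D$, and the rigid motions generated by
$X$ preserve $D$. It follows that $X(x)\cdot\nabla_xG+X(y)\cdot\nabla_yG=0$. Also
$X\cdot\nabla\psi_0=0$, because this function is harmonic and vanishes on
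$\partial D$. These two identities give the claim.
\end{proof}

\subsection{A cluster with adjustable moments}

We now work in scaled variables, in which the total circulation is $1$ and the
kernel is $-\ln|y|$. The cluster consists of a central vortex and $n>2M$ weak
pairs placed near the unit circle. Let $\vartheta_j=2\pi j/n$. The parameter
$\xi=(s,g,u,t,\beta)$ ranges over a neighbourhood of $0$ in the vector space
given by
\[
s\in\C^n,\qquad g\in\R^n,\qquad u\in\R^n\text{ with }\sum u_j=0,\qquad
t_j=\re\sum_{m=2}^Mc_me^{im\vartheta_j}\ \ (c_m\in\C),\qquad\beta\in\C .
\]
For a small $\delta>0$ put $\theta_j=\vartheta_j+u_j$ and
$\delta_j=\delta\sqrt{1+t_j}$. The positions and circulations are
\begin{equation}\label{ring}
\begin{aligned}
y_0&=\delta^2\beta, &\qquad \Gamma_0&=1-\sum_j\delta_j^2(1+g_j),\\
y_j^\pm&=y_0+e^{i\theta_j}\big(1\pm\tfrac12\delta_j(1+s_j)\big), &
\Gamma_j^\pm&=\pm\delta_j+\tfrac12\delta_j^2(1+g_j).
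\end{aligned}
\end{equation}
We also label these $2n+1$ vortices as $(y_a,\Gamma_a)$. Note that
$\sum\Gamma_a=1$ and $\sum|\Gamma_a|=1+O(n\delta)$. When the cluster is alone in
the plane, its forces are
\[
\Phi_a^{\rm free}(\xi)=-\sum_{b\ne a}\frac{\Gamma_a\Gamma_b}{\overline{y_a-y_b}} .
\]

Let $\Phi=(\Phi_a)\in\C^{2n+1}$ be any list of forces, and let $q\in\C^M$ be a list
of target moments. The torque about $y_0$ on the $j$-th pair is
$T_j=\sum_\pm(y_j^\pm-y_0)^\perp\cdot\Phi_j^\pm$. Define the residual
$R^\delta(\xi,\Phi,q)$ by its components
\begin{align*}
R_j^{(1)}&=\delta_j^{-1}e^{-i\theta_j}\Phi_j^+, &
R_j^{(2)}&=\delta_j^{-2}\,e^{i\theta_j}\cdot(\Phi_j^++\Phi_j^-),\\
R_j^{(3)}&=\delta^{-4}\Big(T_j-\frac1n\sum_lT_l\Big), &
R_m^{(4)}&=\delta^{-2}\Big(\sum_a\Gamma_ay_a^m-q_m\Big),\quad1\le m\le M .
\end{align*}
Both $\xi$ and $R^\delta$ lie in real vector spaces of dimension $4n-1+2M$.

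\begin{lemma}\label{ringlemma}
There are $n$, $\rho>0$ and an invertible linear map $\mathsf A$ such that, for
every small $\delta>0$, the following hold for $|\xi|\le\rho$.
\begin{itemize}
\item[(i)] There is $\eta=\eta(\delta)>0$ such that
$|\xi-\mathsf A^{-1}R^\delta(\xi,\Phi,q)|\le\rho$ whenever
$|\Phi-\Phi^{\rm free}(\xi)|\le\eta$ and $|q|\le\eta$.
\item[(ii)] If $R^\delta(\xi,\Phi,q)=0$, and if $\sum_aY(y_a)\cdot\Phi_a=0$ for
every rigid field $Y$, then $\Phi=0$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: the limit $\delta\to0$.} We show that
$R^\delta(\xi,\Phi^{\rm free}(\xi),0)$ converges uniformly near $\xi=0$ to a smooth
map $R^0(\xi)$. By Taylor's formula, for a function $\varphi$ smooth near
$e^{i\theta_j}$,
\begin{equation}\label{pair}
\begin{gathered}
\sum_\pm\Gamma_j^\pm\varphi(y_j^\pm-y_0)=\delta_j^2\,\mathcal D_j\varphi+O(\delta^3),\\
\mathcal D_j\varphi=(1+g_j)\varphi(e^{i\theta_j})
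+\nabla\varphi(e^{i\theta_j})\cdot\big(e^{i\theta_j}(1+s_j)\big).
\end{gathered}
\end{equation}
To leading order, $y_j^+$ feels only the central vortex and its own partner. In
$\Phi_j^++\Phi_j^-$ the mutual forces of the pair cancel, and the central vortex
contributes
$\delta_j^2\mathcal D_j(-1/\bar y)+O(\delta^3)
=\delta_j^2e^{i\theta_j}(\bar s_j-g_j)+O(\delta^3)$.
The other pairs contribute $O(\delta^4)$. Hence
\[
R_j^{(1)}\to\frac1{1+\bar s_j}-1,\qquad R_j^{(2)}\to\re s_j-g_j .
\]
Applying \eqref{pair} to $(y_0+y)^m$ gives
\[
R_m^{(4)}\to\beta\,I_{\{m=1\}}+\sum_j(1+t_j)\big(1+g_j+m(1+s_j)\big)e^{im\theta_j}.
\]

The central vortex and the mutual forces of the $j$-th pair contribute exactly
zero to $T_j$. So only the other pairs contribute, and by \eqref{pair}
\[
\delta^{-4}T_j\to(1+t_j)\sum_{l\ne j}(1+t_l)\,
(\mathcal D_j\otimes\mathcal D_l)\big[-y^\perp\cdot\nabla_y\ln|y-y'|\big].
\]
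If $s=g=0$, then $\mathcal D_j$ is $1+\partial_r$ in polar coordinates, and this
limit is
\begin{equation}\label{torque}
(1+t_j)\sum_{l\ne j}(1+t_l)V'(\theta_j-\theta_l),
\end{equation}
where
\[
V(\theta)=-(1+\partial_r)(1+\partial_{r'})\ln|re^{i\theta}-r'|\Big|_{r=r'=1}
=\frac1{4\sin^2(\theta/2)}-\ln\Big|2\sin\frac\theta2\Big|-1 .
\]
The function $V$ is even, and $V''>0$ on $(0,2\pi)$. Since $V'$ is odd and $M<n$,
we have $R^0(0)=0$.

\emph{Step 2: $\mathsf A=DR^0(0)$ is invertible for large $n$.} Let
$\xi=(s,g,u,t,\beta)$ lie in its kernel. The first two groups of components give
$s=0$ and then $g=0$. The linearization of \eqref{torque} is
\[
\sum_{l\ne j}\big[V''(\vartheta_j-\vartheta_l)(u_j-u_l)+V'(\vartheta_j-\vartheta_l)t_l\big].
\]
Its sum over $j$ is zero, so it vanishes for every $j$. Write
$\hat u_m=\sum_ju_je^{im\vartheta_j}$, and define $\hat t_m$ in the same way. Then
\begin{equation}\label{modes}
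b_m\hat u_m+ia_m\hat t_m=0,\qquad
a_m=\sum_{l=1}^{n-1}V'(\vartheta_l)\sin m\vartheta_l,\quad
b_m=\sum_{l=1}^{n-1}V''(\vartheta_l)(1-\cos m\vartheta_l),
\end{equation}
and $b_m>0$ unless $n$ divides $m$. For $2\le m\le M$ the last group of components
gives $\hat t_m+im\hat u_m=0$. Together with \eqref{modes} this yields
$(b_m+ma_m)\hat t_m=0$.

For $0<|\theta|\le\pi$ we have $V'=-2\theta^{-3}+O(|\theta|^{-1})$ and
$V''=6\theta^{-4}+O(\theta^{-2})$. Therefore
\[
V''(\theta)(1-\cos m\theta)+mV'(\theta)\sin m\theta=m^2\theta^{-2}+O(1),
\]
with a constant depending only on $M$. Hence
$b_m+ma_m\ge(n/2\pi)^2-C_Mn$, which is positive for large $n$. We fix such an $n$.
Then $\hat t_m=0$ for $2\le m\le M$, and so $t=0$. Now \eqref{modes} and
$\sum u_j=0$ give $u=0$, and the component $R^{(4)}_1$ gives $\beta=0$.

\emph{Step 3: conclusion.} Choose $\rho$ so small that
$|\xi-\mathsf A^{-1}R^0(\xi)|\le\rho/2$ for $|\xi|\le\rho$. Then (i) follows from
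Step 1, because for fixed $\delta$ the residual is affine in $(\Phi,q)$.

For (ii), take for $Y$ the rotation about $y_0$. This gives $\sum T_j=0$, so every
$T_j$ is zero. Since $\Phi_j^+=0$, the vector $\Phi_j^-$ is a real multiple of
$y_j^--y_0=e^{i\theta_j}(1+O(\delta))$. Then $R_j^{(2)}=0$ forces $\Phi_j^-=0$.
Constant fields $Y$ now give $\Phi_0=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof that {\rm(B)} implies {\rm(A)}]
Let $\omega_i$ be the restriction of $\omega^r$ to $B_r(z_i)$. The field
$\omega_i\nabla\Psi$ is curl free and compactly supported, so it is the gradient of
a compactly supported function. Hence
\[
0=\int\omega_i\nabla\Psi=\int\omega_i\nabla(\Psi-N*\omega_i).
\]
As $r\to0$, the right side tends to $\kappa_i\nabla\psi_i(z_i)$.
\end{proof}

\begin{proof}[Proof that {\rm(A)} implies {\rm(B)}]
Take $M$ as in \eqref{range}, and $n$, $\rho$, $\mathsf A$ as in Lemma
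\ref{ringlemma}. Let $\mathcal V\subset\C^{kM}$ be a real subspace complementary
to the kernel of $L$, and let $L^{-1}:\operatorname{range}L\to\mathcal V$ be the
inverse of $L|_{\mathcal V}$. Given $r$, we choose three small numbers in the order
$\delta$, $\eps$, $\tau$.

First fix $\delta$ so that Lemma \ref{ringlemma} applies, the cluster
\eqref{ring} lies in $B_2(0)$, and
$\sum|\Gamma_a|\le\min\{2,\,1+r/\max_i|\kappa_i|\}$ for all $|\xi|\le\rho$. Let
$\eps<r/3$, and consider the compact convex set
\[
\mathcal P=\big\{(\xi_1,\dots,\xi_k,Q):\ |\xi_i|\le\rho,\ \ Q\in\mathcal V,\ \
|Q|\le\eps^{M+1/2}\big\}.
\]
To a point of $\mathcal P$ we attach the configuration $c$ whose $i$-th cluster has
positions $x_a=z_i+\eps y_a(\xi_i)$ and circulations
$\gamma_a=\kappa_i\Gamma_a(\xi_i)$, $a\in\mathcal N_i$. These configurations
satisfy \eqref{cluster} and form a compact set $\mathcal C$. For small $\tau<\eps/3$,
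Section 3 provides a smooth vorticity $\omega$ and forces $F_a^\tau(c)$, which are
continuous on $\mathcal P$. Put
\[
\Phi_i=\big(2\pi\eps\kappa_i^{-2}F_a^\tau\big)_{a\in\mathcal N_i},\qquad
q_i=\big(\kappa_i^{-1}\eps^{-m}Q_{i,m}\big)_{m\le M},\qquad
\mathcal F^\tau[\mathbf X]=\sum_i\sum_{a\in\mathcal N_i}X_i(x_a)\cdot F_a^\tau .
\]

The singular interactions within the $i$-th cluster contribute
$\Phi^{\rm free}(\xi_i)$ to $(2\pi\eps\kappa_i^{-2}F_a)_{a\in\mathcal N_i}$. All the
other terms contribute $O(\eps)$. Also $|q_i|=O(\eps^{1/2})$. By Lemma
\ref{force}(i) we can choose $\eps$, and then $\tau$, so small that
\begin{equation}\label{small}
|\Phi_i-\Phi^{\rm free}(\xi_i)|\le\eta,\qquad|q_i|\le\eta,\qquad
|\mathcal F^\tau-\mathcal F|\le\eps^{M+1}\qquad\text{on }\mathcal P .
\end{equation}
If $\mathbf X\in\mathfrak X_0$, then Lemmas \ref{force}(ii) and \ref{killing} give
$\mathcal F^\tau[\mathbf X]=\int\omega\,X\cdot\nabla\Psi=0$. By \eqref{range},
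$\mathcal F^\tau$ lies in the range of $L$.

Let $\Pi$ be the radial retraction of $\mathcal V$ onto its closed ball of radius
$\eps^{M+1/2}$. By \eqref{small} and Lemma \ref{ringlemma}(i), the continuous map
\[
\xi_i\mapsto\xi_i-\mathsf A^{-1}R^\delta(\xi_i,\Phi_i,q_i)\quad(1\le i\le k),\qquad
Q\mapsto\Pi\big(Q-L^{-1}\mathcal F^\tau\big)
\]
sends $\mathcal P$ into itself. By Brouwer's theorem it has a fixed point.

At the fixed point $R^\delta(\xi_i,\Phi_i,q_i)=0$ for all $i$. The components
$R^{(4)}$ say that the first $M$ moments of the clusters are exactly $Q$. So Lemma
\ref{expand} and \eqref{small} give
\[
|Q-L^{-1}\mathcal F^\tau|=|L^{-1}(LQ-\mathcal F^\tau)|\le C\eps^{M+1},
\]
with $C$ independent of $\eps$ and $\tau$. If $\eps$ was chosen so that
$C\eps^{1/2}<1$, then $\Pi$ leaves this vector unchanged, and therefore
$\mathcal F^\tau=0$.

Thus each $\Phi_i$ satisfies both hypotheses of Lemma \ref{ringlemma}(ii), and all
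the forces $F_a^\tau$ vanish. By Lemma \ref{force}(iii), $\omega$ is steady. Its
support lies in $\bigcup B_{3\eps}(z_i)$. In $B_r(z_i)$ its integral is $\kappa_i$,
and its $L^1$ norm is $|\kappa_i|\sum|\Gamma_a|\le|\kappa_i|+r$. This proves (B)
and the last assertion of the theorem.
\end{proof}

\section{Proofs of Theorems \ref{fold} and \ref{plane}}

For a bounded $\omega$ with compact support and an affine field $X$,
symmetrization gives
\begin{equation}\label{self}
\int\omega\,X\cdot\nabla(N*\omega)\,dx
=-\frac1{4\pi}\iint\re\frac{X(x)-X(y)}{x-y}\,\omega(x)\omega(y)\,dx\,dy .
\end{equation}

We shall use the sharp Saint-Venant inequality of Brasco, De Philippis and
Velichkov \cite{BDV}. For a bounded open set $A\subset\R^2$ let $T(A)=\int_Au$,
where $u\in H_0^1(A)$ solves $-\Delta u=1$. Let $\alpha(A)$ be the minimum of
$|A\triangle B'|/|A|$ over all discs $B'$ with $|B'|=|A|$. Then there is an
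absolute constant $c_0>0$ such that
\begin{equation}\label{BDV}
\mathcal S(A):=\frac1{4\pi}-\frac{2T(A)}{|A|^2}\ge c_0\,\alpha(A)^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{fold}]
Rotate the coordinates so that $e=(1,0)$. Subscripts on $H$ and $U$ denote partial
derivatives. For $\zeta$ near $z$ write
\[
-h(x,\zeta)=\re\sum_{m\ge0}\lambda_m(\zeta)(x-\zeta)^m,\qquad
|\lambda_m|+|\nabla\lambda_m|\le C^{m+1}.
\]

\emph{Step 1: the strain at a fold.} Let $U=4\pi H$. For any conformal map $g$ of
$D$ onto the unit disc, $U=\ln\big(|g'|/(1-|g|^2)\big)$, so $\Delta U=4e^{2U}$.
Choose $g$ with
\[
g(x)=g'(\zeta)(x-\zeta)\big(1+b_1(x-\zeta)+b_2(x-\zeta)^2+\cdots\big).
\]
Then $h(x,\zeta)=\frac1{2\pi}\ln|g(x)/(x-\zeta)|$, so
$\lambda_2(\zeta)=-\frac1{2\pi}(b_2-\frac12b_1^2)$. With
$\partial=\frac12(\partial_1-i\partial_2)$ we also have $\partial U(\zeta)=b_1$ and
$\partial^2U(\zeta)=3b_2-2b_1^2$. Therefore
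\[
\lambda_2=-\frac1{6\pi}\Big(\partial^2U+\frac12(\partial U)^2\Big).
\]
At $z$ we have $\nabla U=0$ and $U_{11}=U_{12}=0$. The equation $\Delta U=4e^{2U}$
then gives $U_{22}>0$ and $U_{122}=-U_{111}$. So $\partial^2U=-U_{22}/4$ and
$\re\partial_1\partial^2U=U_{111}/2$ at $z$, and
\begin{equation}\label{strain}
H_{22}(z)>0,\qquad\lambda_2(z)\ne0,\qquad
\partial_1\ln|\lambda_2|(z)=-\frac{2H_{111}(z)}{H_{22}(z)} .
\end{equation}

\emph{Step 2: the moments of a steady patch.} Suppose that there is a sequence of
steady patches $A$ shrinking to $z$, with $\diam A\le\Lambda\eps$, where
$\eps=|A|^{1/2}$. We omit the index. Let $\omega=I_A/|A|$, let $\zeta$ be the
centroid of $A$, and put
\[
\alpha=\alpha(A),\qquad\mathcal S=\mathcal S(A),\qquad
q_m=\int\omega(x)(x-\zeta)^m\,dx .
\]
Then $q_1=0$. The optimal disc $B'$ meets $A$, and its centre is within
$C\eps\alpha$ of $\zeta$. By the mean value property on $B'$,
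\begin{equation}\label{qm}
|q_m|\le(C\eps)^m\alpha\qquad(m\ge2).
\end{equation}
Write $G\omega=N*\omega+\varphi$ and $\varphi=\re\sum a_m(x-\zeta)^m$. Then
$|a_m|\le C^{m+1}$ and $a_2\to\lambda_2(z)$.

If $\mu$ is the value of $G\omega$ on $\partial A$, then $|A|(G\omega-\mu)$ is the
function $u$ in the definition of $T(A)$. Integration by parts gives, for every
affine field $X$,
\begin{equation}\label{virial}
\int\omega\,X\cdot\nabla\varphi+\int\omega\,X\cdot\nabla(N*\omega)
=-\frac{T(A)}{|A|^2}\operatorname{div}X .
\end{equation}
Take $X=x-\zeta$ and $X=i(x-\zeta)$. With \eqref{self} we obtain
\begin{equation}\label{dil}
\sum_{m\ge2}m\,a_mq_m=\mathcal S .
\end{equation}
Next take the divergence-free field $X=\overline{a_2(x-\zeta)}$. The kernel in
\eqref{self} is then bounded, and its integral vanishes when $A$ is a disc. So the
second term of \eqref{virial} is $O(\alpha)$. The first term is
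\[
2|a_2|^2\int|x-\zeta|^2\omega+O(\eps^3)\ge\pi^{-1}|a_2|^2\eps^2+O(\eps^3).
\]
Hence $\eps^2\le C\alpha$, and in particular $\mathcal S>0$. By \eqref{qm} and
\eqref{BDV}, for any fixed $K$,
\[
\sum_{m\ge3}K^m|q_m|=O(\eps^3\alpha)=O(\eps\alpha^2)=O(\eps\mathcal S).
\]
Now \eqref{dil} yields
\begin{equation}\label{q2}
q_2=\frac{\mathcal S}{2\lambda_2(z)}\,\big(1+o(1)\big).
\end{equation}
Since $q_2=O(\eps^2)$, we also have $\mathcal S\to0$.

\emph{Step 3: the force.} Constant fields in \eqref{virial} give
$\int\omega\nabla\varphi=0$. This means that $v=0$ is a critical point of
\[
v\mapsto\frac12\iint h(x+v,y+v)\,\omega(x)\omega(y)\,dx\,dy
=H(\zeta+v)-\re\sum_{m\ge2}\lambda_m(\zeta+v)q_m+O(\mathcal S^2).
\]
The expansion is obtained by writing $\omega=\delta_\zeta+(\omega-\delta_\zeta)$.
It holds in $C^1$, because $\omega-\delta_\zeta$ is of size $O(\mathcal S)$ on
functions harmonic in a fixed disc. By \eqref{q2},
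\[
\nabla H(\zeta)=\tfrac12\mathcal S\,\nabla\ln|\lambda_2|(z)+o(\mathcal S).
\]
Write $\zeta-z=(s,t)$. The second component of this identity gives
$t=O(s^2+\mathcal S)$. Consequently
$H_1(\zeta)=\frac12H_{111}(z)s^2+o(s^2+\mathcal S)$. By \eqref{strain}, the first
component becomes
\[
H_{111}(z)\Big(\frac{s^2}2+\frac{\mathcal S}{H_{22}(z)}\Big)=o(s^2+\mathcal S).
\]
This is impossible, since $H_{111}(z)\ne0$, $H_{22}(z)>0$ and $\mathcal S>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
The identity $\sum z_i\cdot F_i=0$ gives $\sum_{i\ne j}\kappa_i\kappa_j=0$. Suppose
that $\omega$ exists, and let $\omega_i=\omega I_{B_i}$. As in Section 5,
$\omega_i\nabla\Psi=\nabla b_i$ with $b_i\in C_c^\infty(B_i)$. Taking $X=x$ in
\eqref{self}, we get
\begin{equation}\label{sum}
8\pi\sum_i\int b_i=\Big(\sum_i\kappa_i\Big)^2=\sum_i\kappa_i^2 .
\end{equation}

Fix $i$. Replacing $\omega$ by $-\omega$ does not change $b_i$, so we may assume
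$\kappa_i>0$. For $t>0$ let $E_t=\{b_i>t\}$ and $m(t)=\int_{E_t}\omega$. If $t$ is a
regular value of $b_i$, then on $\partial E_t$ we have $\omega>0$, and
$\nabla\Psi=\nabla b_i/\omega$ is an inner normal. By the divergence theorem and
the coarea formula,
\[
m(t)=\int_{\partial E_t}|\nabla\Psi|\,ds,\qquad
-m'(t)=\int_{\partial E_t}\frac{ds}{|\nabla\Psi|}.
\]
The Cauchy--Schwarz and isoperimetric inequalities give $-mm'\ge4\pi|E_t|$. Almost
every $t$ is regular and $m$ is monotone. Integration in $t$ therefore yields
\[
\kappa_i^2\ge m(0+)^2\ge8\pi\int(b_i)_+\ge8\pi\int b_i .
\]
By \eqref{sum}, equality holds throughout. Thus $m(0+)=\kappa_i$. Moreover, for
almost every small $t>0$ the set $E_t$ is a disc, on whose boundary both $\Psi$ and
$|\nabla\Psi|$ are constant.

For such $t$, extend $\Psi|_{E_t}$ to the plane by a radial harmonic function so
that the result is $C^1$. The extension has Laplacian $-\omega I_{E_t}$, and its
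gradient vanishes at infinity. So it differs from $N*(\omega I_{E_t})$ by a
constant. It follows that $\nabla N*(\omega-\omega I_{E_t})=0$ in $E_t$.

As $t\downarrow0$, the discs $E_t$ increase and $\omega I_{E_t}\to\omega_i$ boundedly
and in $L^1$. Hence $\nabla N*(\omega-\omega_i)$ vanishes in a disc. By
analyticity it vanishes everywhere outside $\bigcup_{j\ne i}\overline{B_j}$. But for
$j\ne i$ its flux out of a slightly larger disc around $B_j$ is $-\kappa_j\ne0$.
This contradiction proves the theorem.
\end{proof}

\end{document}
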